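\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\BA{\mathbb A}
\def\BC{\mathbb C}
\def\BQ{\mathbb Q}
\def\BZ{\mathbb Z}
\def\CO{\mathcal O}
\def\CZ{\mathcal Z}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\fb{\mathfrak b}
\def\be{\mathbf e}
\def\la{\langle}
\def\ra{\rangle}
\def\om{\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Components of character varieties of two-bridge links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
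We classify the irreducible components of the $\SL_2(\BC)$ character variety of an arbitrary two-bridge knot or link, apart from components whose degree is at most a fixed power of the longest twist. Besides one principal component, only the three known kinds occur: those coming from a simpler two-bridge link, from a Heckoid group, or from the symmetry exchanging the two tunnels. When the determinant exceeds a fixed power of the longest twist and there is no such symmetry, the principal component is the canonical component. It is defined over $\BQ$ and carries almost all of the degree. The proof turns a factorization into a congruence for a twisted Dedekind sum, and shows that this congruence forces the continued fraction of the link to fold.
\end{abstract}

\maketitle

\section{Introduction}

The $\SL_2(\BC)$ character variety of a cusped hyperbolic 3-manifold is an affine algebraic set which usually has several irreducible components. A component through the character of a discrete faithful representation is called \emph{canonical}. Canonical components govern hyperbolic Dehn filling \cite{Thurston}, and ideal points of character varieties produce essential surfaces \cite{CS}. A basic problem is therefore to find the components and to decide which are canonical. Petersen and Tran \cite{PT} solved it for the hyperbolic two component double twist links $J(k,l)$. There the irreducible characters fill out one component if $k\ne l$, and two if $k=l$ and $|l|>3$.

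Here we take up this problem for all two-bridge knots and links. Up to mirror image these are the links $\fb(r)$ with $r=q/p\in(0,1)$ in lowest terms and $q$ odd. The link is a knot when $p$ is odd. Throughout, $A\ge2$ is the largest entry in the continued fraction of $r$, which measures the longest twist in the four plat. Let $X(r)$ be the closure of the set of irreducible characters. It is a hypersurface in the coordinates $x=\tr a$, $y=\tr b$, $z=\tr ab$, where $a,b$ are the standard meridians and $x=y$ for knots. By degree we mean degree in $z$, so $X(r)$ has degree $\lfloor (p-1)/2\rfloor$. Its points with $x=y=0$ are the \emph{dihedral characters}
\[P_\zeta=(0,0,-\zeta-\zeta^{-1}),\qquad \zeta^p=1,\quad \zeta\neq\pm1.\]
We call $P_\zeta$ \emph{primitive} if $\zeta$ has order $p$.

For $s\in\BQ\cup\{\infty\}$ let $T_s$ be the trace of the simple loop of slope $s$ on the bridge sphere. Let $\Gamma_s$ be the group generated by the reflections in the edges of the Farey tessellation which end at $s$. Three constructions are known to split components off $X(r)$; see Section~\ref{sec:charvar}. The main theorem says that they account for every large component except the principal one.

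\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. If $V$ is an irreducible component of $X(r)$ over $\BC$ and $\deg V>A^C$, then one of the following holds.
\begin{enumerate}
\item[(a)] \emph{(Principal.)} $V$ contains a primitive dihedral character.
\item[(b)] \emph{(Ohtsuki--Riley--Sakuma.)} $V$ is a component of $X(r')$, where $r'$ has denominator $p'<p$ of the same parity as $p$, and $r$ lies in the $\la\Gamma_\infty,\Gamma_{r'}\ra$-orbit of $\infty$ or $r'$.
\item[(c)] \emph{(Heckoid.)} There are a slope $v$ and a root of unity $\om\ne\pm1$ with $T_v=-\om-\om^{-1}$ on $V$. Moreover $r$ lies in the orbit of $\infty$ under the group generated by $\Gamma_\infty$ and the translation of the Farey tessellation about $v$ by the order of $\om$.
\item[(d)] \emph{(Symmetric.)} $q^2\equiv1\pmod p$, and $T_{\sigma s}=T_s$ on $V$ for all $s$, where $\sigma$ is the reflection of the Farey tessellation exchanging $\infty$ and $r$.
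\end{enumerate}
\end{theorem}

We next show that there is only one principal component, and we locate the canonical component. We enlarge $C$ whenever necessary.

\begin{theorem}\label{thm:canonical}
Suppose that $p>A^C$. Then all primitive dihedral characters lie on a single component $X_{pr}(r)$. It is defined over $\BQ$ and has degree at least $\frac12(p-p^{3/5})$.

If $q^2\not\equiv1\pmod p$, then $X_{pr}(r)$ is the only canonical component.

If $q^2\equiv1\pmod p$ and $\fb(r)$ is a knot, then the canonical component $X_0(r)$ is defined over $\BQ$ and is different from $X_{pr}(r)$, and alternative (d) may be replaced by $V=X_0(r)$.
\end{theorem}

The number $A$ is at most the crossing number, while $p$ grows exponentially with the number of twist regions. So $p>A^C$ holds as soon as the number of twist regions exceeds a constant times the logarithm of the crossing number. If $p$ has no small prime factor we get an exact criterion.

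\begin{corollary}\label{cor:criterion}
Suppose that every prime factor of $p$ exceeds $A^C$. Then $X(r)$ is irreducible if and only if $q^2\not\equiv1\pmod p$ and there is no $r'$ of denominator $1<p'<p$ whose $\la\Gamma_\infty,\Gamma_{r'}\ra$-orbit contains $r$.
\end{corollary}

Finally we treat components of small degree. Call a component \emph{new} if it is not of type (c) and is not a component of any $X(r')$ with smaller denominator. For new components the dichotomy found for double twist links persists.

\begin{theorem}\label{thm:new}
Fix a bound on $A$. For all but finitely many $r$, every new component of $X(r)$, of any degree, is $X_{pr}(r)$ or is of type (d). If $q^2\not\equiv 1\pmod p$, the canonical component is the only new component. For knots with $q^2\equiv1\pmod p$, every new component is $X_0(r)$ or $X_{pr}(r)$.
\end{theorem}

\begin{remark}
This falls short of a complete classification in two ways. We do not show that components of degree at most $A^C$ are of types (a)--(d). Also, the theorems say nothing when $p\le A^C$, so they complement the results of \cite{MPvL,PT} and do not contain them. We have not tried to compute $C$.
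\end{remark}

\section{Character Varieties}\label{sec:charvar}

For background on character varieties see \cite{CS,MPvL}. All components are taken over $\BC$. We write $\mu_N$ for the group of $N$th roots of unity and $\den s$ for the denominator of $s$. For an algebraic number $\theta$, let $\|\theta\|$ be the largest modulus of a conjugate. An algebraic integer with $\|\theta\|<1$ is zero.

Riley \cite{Riley84} found the defining polynomial of $X(r)$ for knots; for links see \cite{LT}. Components of type (b) come from the epimorphisms of Ohtsuki, Riley and Sakuma \cite{ORS}; see also \cite{Chesebro}. Those of type (c) go back to Riley's Heckoid polynomials \cite{Riley92}, and the corresponding epimorphisms were constructed by Lee and Sakuma \cite{LS}. An example is the knot $8_{11}$, with $r=19/27$ and $v=2/3$. The splitting in (d) was observed by Ohtsuki \cite{Ohtsuki}. Computed examples appear in \cite{Chu}.

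Upper bounds for the number of components have mostly been proved for explicit families: twist knots \cite{Burde}, double twist knots \cite{MPvL}, double twist links \cite{PT}, and some further families with few twist regions \cite{NST}. We use the known facts that dihedral characters are smooth points and that every component contains one; compare \cite{Burde} and \cite[Section 6]{LZ}.

Our argument begins by differentiating $X(r)$ at a dihedral character. If $X(r)$ is reducible, the derivative has an unexpectedly small denominator (Section~\ref{sec:links}). The derivative is a sum over the lattice points of a cone. In Section~\ref{sec:cones} we show how to recover individual terms of such a sum from its value at a root of unity. For this we use the cocycle property of Shintani's cone sums, as developed by Solomon \cite{Solomon}. In Section~\ref{sec:structure} we deduce that the Farey path from $\infty$ to $r$ folds onto a shorter path.

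\section{Two-Bridge Links}\label{sec:links}

We identify the slope $j/m$ with the primitive vectors $\pm(m,j)$, and let $\GL_2(\BZ)$ act accordingly. The complement of the upper tangle has fundamental group $\la a,b\ra$. The group of $\fb(r)$ is its quotient by the loop $\alpha_r$ of slope $r$. Let $\BA$ be $\BC^3(x,y,z)$ if $p$ is even, and the plane $x=y$ if $p$ is odd.

Put $\kappa_s=x^2+y^2$ if $\den s$ is even, and $\kappa_s=2xy$ if it is odd. The trace identities of the four punctured sphere \cite{Goldman} say that for each Farey triangle $\{u,w,u+w\}$,
\begin{gather}
T_{u+w}+T_{u-w}+T_uT_w=\kappa_{u+w},\label{eq:edge}\\
\sum T_s^2+\prod T_s=\sum\kappa_sT_s+4-2x^2-2y^2-x^2y^2,\label{eq:cubic}
\end{gather}
where $s$ runs over the three vertices. We have $T_\infty=2$, $T_0=z$ and $T_1=xy-z$. Every solution of these equations with $T_\infty=2$ arises from some $z$, because \eqref{eq:cubic} then reads $(T_0+T_1-xy)^2=0$.

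Call $\gamma\in\GL_2(\BZ)$ \emph{compatible} if $\kappa_{\gamma s}=\kappa_s$ on $\BA$ for all $s$. This is automatic for $p$ odd. For $p$ even it means that $\gamma$ preserves the parity of denominators. If $\gamma$ is compatible then $s\mapsto T_{\gamma s}$ also solves \eqref{eq:edge} and \eqref{eq:cubic}. So if $T_{\gamma s}=T_s$ at the vertices of one triangle, then this holds for all $s$.

We use two facts from \cite[Section 4]{ORS}. First, $T_{\delta s}=T_s$ for $\delta\in\Gamma_\infty$. Second, if $s$ is in the $\la\Gamma_\infty,\Gamma_{r'}\ra$-orbit of $\infty$ or $r'$, then $\alpha_s$ is trivial in the group of $\fb(r')$.

\begin{definition}
Let $\psi_\zeta:\BZ^2\to\BC^*$ be given by $\psi_\zeta(m,j)=\zeta^m(-1)^j$. For a component $V$ of $X(r)$ let $J(V)=\{\zeta\in\mu_p\setminus\{\pm1\}: P_\zeta\in V\}$.
\end{definition}

By \eqref{eq:edge}, at the point $(0,0,-\zeta-\zeta^{-1})$ we have
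\begin{equation}\label{eq:dihedral}
T_s=-\psi_\zeta(s)-\psi_\zeta(s)^{-1}.
\end{equation}
Let $\epsilon_k=(-1)^{\lfloor kr\rfloor}$ for $0<k<p$, and let $w_r=b^{\epsilon_1}a^{\epsilon_2}b^{\epsilon_3}\cdots$, a word of $p-1$ letters. The relation $\alpha_r=1$ is $aw_r=w_rb$ for $p$ odd and $aw_r=w_ra$ for $p$ even. The next lemma is standard.

\begin{lemma}\label{lem:model}
The set $X(r)$ is a hypersurface in $\BA$. An irreducible character in $\BA$ lies on it if and only if $T_r=2$. Near each $P_\zeta$ it is the graph of $z$ as a function of the other coordinates. Each component $V$ is the zero set of a polynomial $f_V$ which is monic in $z$ and has algebraic integer coefficients, and $|J(V)|=2\deg V$.
\end{lemma}

\begin{proof}
Write $w_r$ in terms of $1,a,b,ab$ and use $\epsilon_{p-k}=\epsilon_k$. This gives $aw_r-w_rb=\varphi\,(a-b)$ for $p$ odd and $aw_r-w_ra=\varphi\,(ab-ba)$ for $p$ even, where $\varphi$ is an integer polynomial on $\BA$ (see \cite{Riley84,LT}). Taking determinants,
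\[2-T_r=\varphi^2\,(2-x^2+z)\quad\text{or}\quad 2-T_r=\varphi^2\,(4+xyz-x^2-y^2-z^2).\]
The last factors do not vanish at irreducible characters. By \eqref{eq:edge}, $T_r$ has degree $p$ in $z$ and leading coefficient $\pm1$. So $\pm\varphi$ is monic in $z$, and its monic factors have algebraic integer coefficients. By \eqref{eq:dihedral} the zeros of $\varphi(0,0,z)$ are simple and are the $P_\zeta$, which are irreducible characters. All the assertions follow.
\end{proof}

Using $\Gamma_\infty$, and replacing $b$ by $b^{-1}$ if necessary, we see that the first two assertions hold for every non-integral rational slope whose denominator has the parity of $p$.

We now compute the first variation of $X(r)$ at a dihedral character.

\begin{definition}
Let $\la t\ra=\dist(t,2\BZ)$ and $B(X)=\sum_{m=0}^{p-1}\frac12\big(p\la mr\ra-m\big)X^m$.
\end{definition}

The coefficients of $B$ are integers because $q$ is odd. Since $\la (m+p)r\ra=1-\la mr\ra$, the series $\sum_{m\ge0}\la mr\ra X^m$ is a rational function. Its value at $\zeta\in\mu_p\setminus\{1\}$ is
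\begin{equation}\label{eq:B}
\frac12\sum_{m=0}^{p-1}\la mr\ra\zeta^m+\frac1{2(1-\zeta)}=\frac{B(\zeta)}p.
\end{equation}

\begin{lemma}\label{lem:variation}
Along $x=y$, the branch of $X(r)$ through $P_\zeta$ is
\[z=-\zeta-\zeta^{-1}-(\zeta-\zeta^{-1})\frac{B(\zeta)}p\,x^2+O(x^3).\]
\end{lemma}

\begin{proof}
Put $\rho=\sqrt{1-x^2/4}$, $t=x/2\rho$ and $n_k=\left(\begin{smallmatrix}0&Z^k\\-Z^{-k}&0\end{smallmatrix}\right)$. Represent the branch by $a=x/2+\rho n_0$ and $b=x/2+\rho n_1$, where $Z=Z(x)$ and $Z(0)=\zeta$. Then $z=x^2/2-\rho^2(Z+Z^{-1})$.

For $\epsilon=\pm1$ we have $a^\epsilon=\epsilon\rho(1-\epsilon tn_0)n_0$, and similarly for $b$. Move the factors $n_0,n_1$ in $w_r$ to the right using $n_jn_kn_j^{-1}=n_{2j-k}$. The relation becomes $n_0U=Un_p$, where $U=\prod_{k=1}^{p-1}(1-\epsilon_ktn_k)$. Its upper right entry gives
\[Z^p=U_{22}/U_{11}=1-\frac{x^2}4\sum_{0<k<l<p}\epsilon_k\epsilon_l(\zeta^{l-k}-\zeta^{k-l})+O(x^3).\]
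Extend $\epsilon_k$ to all $k$ as the sign of $\sin\pi kr$, so that $\epsilon_0=0$ and $\epsilon_{k+p}=-\epsilon_k$. Then the sum is $\sum_{m=1}^{p-1}\zeta^m\sum_{k\bmod p}\epsilon_k\epsilon_{k+m}$. Reindexing by $kq$ shows that the inner sum is $p(1-2\la mr\ra)$. Hence $Z=\zeta(1-Sx^2/4)+O(x^3)$, where $S=-1-2\sum_{m<p}\la mr\ra\zeta^m$. The coefficient of $x^2$ in $z$ is therefore
\[\tfrac14(\zeta-\zeta^{-1})\Big(S+\frac{\zeta+1}{\zeta-1}\Big),\]
and \eqref{eq:B} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:divisible}
Let $V$ be a component and $\zeta\in J(V)$. Then $B(\zeta)$ is divisible by $\prod_{\zeta'\in\mu_p\setminus J(V)}(\zeta-\zeta')$. If the order $d$ of $\zeta$ is the largest order occurring in $J(V)$, then $p/d$ divides $B(\zeta)$, and for $p$ even it also divides $B(-\zeta)$.
\end{proposition}

\begin{proof}
Substitute the branch of Lemma~\ref{lem:variation} in $f_V$ and take the coefficient of $x^2$. This shows that $\partial_zf_V(P_\zeta)(\zeta-\zeta^{-1})B(\zeta)/p$ is an algebraic integer. Up to a unit, $\partial_zf_V(P_\zeta)(\zeta-\zeta^{-1})$ is the product of $\zeta-\zeta'$ over $J(V)\setminus\{\zeta\}$, and $p$ is the same product over $\mu_p\setminus\{\zeta\}$. This proves the first claim.

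The product of $\zeta-\zeta'$ over $\mu_p\setminus\mu_d$ is $p/d$ times a unit. A factor in it is a unit unless $\zeta'/\zeta$ has prime power order $\ell^k$. In that case $\ell^k\nmid d$, so $\zeta'$ has order $\operatorname{lcm}(d,\ell^k)>d$ and is not in $J(V)$. Thus $p/d$ divides the product in the first claim. For $p$ even, $(x,y,z)\mapsto(x,-y,-z)$ carries $V$ to a component $V'$ with $J(V')=-J(V)$. Apply the first claim to $V'$ and $-\zeta$.
\end{proof}

\section{Cone Sums at Roots of Unity}\label{sec:cones}

\begin{definition}
For independent $u,w\in\BZ^2$ let
\[\Theta(u,w)=\operatorname{sign}\det(u,w)\ \sideset{}{'}\sum_{\eta}\eta\,X^\eta .\]
Here $\eta$ runs over the lattice points in the cone spanned by $u$ and $w$, and points on the two boundary rays have weight $\frac12$. For dependent $u,w$ let $\Theta(u,w)=0$.
\end{definition}

This is a vector valued rational function of $X\in\operatorname{Hom}(\BZ^2,\BC^*)$. It has the following elementary properties; compare \cite{Solomon}.
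\begin{enumerate}
\item[($\Theta1$)] It depends only on the slopes of $u$ and $w$, because the sum over a half plane is zero as a rational function. Also $\Theta(u,v)+\Theta(v,w)=\Theta(u,w)$.
\item[($\Theta2$)] $\Theta(\gamma u,\gamma w)(X)=\det\gamma\cdot\gamma\,\Theta(u,w)(X\circ\gamma)$ for $\gamma\in\GL_2(\BZ)$.
\item[($\Theta3$)] For a linear form $\lambda$, the function $(1-X^u)^2(1-X^w)^2\lambda\Theta(u,w)$ is a Laurent polynomial supported in $[0,2]u+[0,2]w$. It has $O(|\det(u,w)|)$ terms. Its coefficients lie in $\frac12\lambda(\BZ^2)$ and are $O(|\lambda(u)|+|\lambda(w)|)$.
\end{enumerate}

For the rest of this section fix a surjection $\psi:\BZ^2\to\mu_N$ and put $\CO=\BZ[\mu_N]$. Cone sums will be evaluated at $X=\psi$. A \emph{frame} is a basis $(w,v)$ with $\det(w,v)=1$. Given a frame, put $W=\psi(w)$ and $\om=\psi(v)$, and let $c$ be the order of $\om$. We write vectors as $\eta=nw+jv$, describe slopes by the coordinate $\xi=j/n$, and put $\lambda_\xi(\eta)=n\xi-j$.

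\begin{definition}
A rational number $\xi\in(0,K]$ is \emph{$K$-good} if $\psi=-1$ on the primitive vectors of slope $\xi$, if $\den\xi\ge N^{1/2}$, and if $|n\lambda_\xi(\eta)|\ge1/K$ whenever this quantity is not zero. For such $\xi$, and $W\neq1$, let
\[F(\xi)=\lambda_\xi\Theta(w,\xi)\in\BQ(\mu_N).\]
\end{definition}

Summing first over $j$, we see that $F(\xi)$ is the value at $X=W$ of the rational function
\begin{equation}\label{eq:Psi}
\sum_{n\ge1}\Psi(n\xi)X^n,\qquad\text{where}\quad\Psi(t)=\frac t2+\sum_{1\le j\le t}(t-j)\om^j .
\end{equation}
The function $\Psi$ is the sum of a polynomial and a function $\Phi$ of period $c$:
\begin{equation}\label{eq:Phi}
\Psi(t)=\Phi(t)-\Phi(0)+\frac{1+\om}{2(1-\om)}\,t\quad(c\ge2),\qquad \Psi(t)=\Phi(t)+\frac{t^2}2\quad(c=1).
\end{equation}
For $c\ge2$, $\Phi$ is the piecewise linear function with $\Phi(j)=\om^{j+1}/(1-\om)^2$ at the integers. For $c=1$, $\Phi(t)=\frac12\{t\}(1-\{t\})$. The function $\Phi$ is even when $c\le2$, and $\Psi(t)=\frac12\la t\ra$ when $c=2$.

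The next proposition recovers many coefficients of the series \eqref{eq:Psi} from the single number $F(\xi)$, by operations which preserve integrality.

\begin{proposition}\label{prop:extract}
Fix $\varepsilon>0$ and let $N$ be large in terms of $\varepsilon$. Let $K\ge\max(c,N^\varepsilon)$, let $L$ be an integer with $K^{20}\le L\le N^{1/100}$, and let $\xi_1,\xi_2$ be $K$-good. Then there are a nonzero $D\in(1-W)^2\CO$ with $\|D\|\le K$, and $\BQ$-linear maps $\Lambda_n:\BQ(\mu_N)\to\BQ(\om)$ with $\Lambda_n(\CO)\subset\BZ[\om]$, such that the following hold.
\begin{enumerate}
\item[(i)] For $i=1,2$ and all $n$ in an interval $I\subset[1,L)$ of at least $L^{1/2}$ integers,
\[\|\Lambda_n(DF(\xi_i))-\Psi(n\xi_i)\|\le L^{10}N^{-2}.\]
\item[(ii)] If both denominators are at most $N^{3/2}$, then the difference in (i) is zero, and $8\den(\xi_i)DF(\xi_i)$ is an integer combination of at most $L^4$ elements of $\mu_N$.
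\item[(iii)] If $|\xi_1-\xi_2|\le L^{-6}$, then $\|D(F(\xi_1)-F(\xi_2))\|\le K^9/L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $e=N/c$, and define $\nu:\mu_N\to\BZ/e$ by $\nu(W^n\om^j)=n$. Call $g\in\mu_N$ \emph{near} if $\nu(g)$ has a representative in $[-6KL,6KL]$. Let $\varpi$ be the number of primes dividing $N$, so that $3^\varpi=N^{o(1)}$.

First we define $\Lambda_n$. For each prime $\ell\mid N$ with $\ell\nmid c$, choose $t_\ell\in\mu_N$ of order $\ell$ at random. A given product of $k\ge1$ distinct $t_\ell$ has image under $\nu$ uniformly distributed among the elements of a fixed squarefree order. So it is near with probability at most $2^k\cdot12KL/e$. Since $3^\varpi\cdot12KL<e$, we can choose the $t_\ell$ so that no such product is near. Put
\[\Pi=\prod_\ell(1-t_\ell),\qquad\Lambda_n(\theta)=\frac1e\operatorname{Tr}_{\BQ(\mu_N)/\BQ(\om)}(W^{-n}\Pi\theta).\]
Suppose $\theta$ is written as a rational combination of elements of $\mu_N$. Then $\Lambda_n(\theta)$ is obtained by expanding $\Pi\theta$, keeping the terms with $\nu=n$, and dividing by $W^n$. Indeed, the average of $g^k$ over the $e$ residues $k\equiv1\pmod c$ modulo $N$ is $g$ for $g\in\mu_c$ and is $0$ otherwise. The residues $k$ which are not units send $\Pi$ to zero, and the others give the trace. Hence $\Lambda_n(\CO)\subset\BZ[\om]$. Also $\|\Lambda_n(\theta)\|\le\|\Pi\theta\|$.

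Next we subdivide the cones. Let $\xi$ be either $\xi_i$ and write $\lambda=\lambda_\xi$. Regard the convergents of $\xi$ as vectors with $n>0$. Since $\xi$ is $K$-good, their denominators grow by a factor of at most $K$ at each step. Put $S_k=LK^{2k-2}$. Let $u_0=Lw$, and let $u_1$ be the first convergent with $n\ge L$. For $k\ge2$, as long as $KS_k<\den\xi$ and $S_k\le N^{10}$, let $\eta,\eta'$ be the first two convergents with $n\ge S_k$. They satisfy $n\le K^2S_k$ and $|\lambda|\le1/S_k$. We will choose $u_k=m\eta$ or $u_k=m\eta'$, with $1\le m\le K$ if $S_k\le N^2/L^2$ and $1\le m\le L^2$ otherwise. We do this successively, for $\xi_1$ and then for $\xi_2$, so that:
\begin{quote}
$(*)$ No nonempty product of the $t_\ell$, each used at most once, and the $\psi(u_k)$ with $k\ge2$, each used at most twice, is near.
\end{quote}
There are $O(1/\varepsilon)$ vectors $u_k$. So at each stage there are at most $K^{1/2}$ products $g$, including the empty one. We need $g\psi(u_k)$ and $g\psi(u_k)^2$ not to be near for any of them.

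Suppose that $S_k>N^2/L^2$. Since $\eta,\eta'$ is a basis, one of them has image of order at least $\sqrt e>2L^2$ in $\BZ/e$. For this vector at most $2K^{1/2}(12KL+1)<L^2$ values of $m\le L^2$ are excluded.

Suppose that $S_k\le N^2/L^2$ and that every choice fails. By the pigeonhole principle there are $1\le m,m'\le2K$ such that $n(m\eta)$ and $n(m'\eta')$ are within $12KL$ of multiples $le$ and $l'e$ of $e$. Since $S_k>12KL$, we have $1\le l,l'\le4K^3S_k/e$. The nonzero vector $l'm\eta-lm'\eta'$ then has
\[|n|\le96K^4LS_k/e<\den\xi,\qquad|\lambda|\le16K^4/e<1.\]
These bounds show that $n\lambda\ne0$ and that $|n\lambda|\le1536K^{10}/L<1/K$. This contradicts goodness. So $(*)$ can be arranged.

Let $D$ be the product of $(1-\psi(u))^2$ over $u=u_0$ and over all the $u_k$ with $k\ge1$ attached to $\xi_1$ and to $\xi_2$. No factor vanishes, and $\|D\|$ is bounded in terms of $\varepsilon$. By ($\Theta1$),
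\[F(\xi)=\lambda\Theta(u_0,u_1)+\sum_{k\ge1}\lambda\Theta(u_k,u_{k+1}),\]
where in the last term $u_{k+1}$ means the primitive vector of slope $\xi$. For that vector the factor $(1-\psi)^2$ is just $4$. We estimate the terms using ($\Theta3$).

Consider the first term. Multiply it by the factors $(1-X^u)^2$ belonging to $u_0$ and to the two vectors $u_1$. The result is a Laurent polynomial supported in $0\le n\le6KL$. Its terms with $n<L$ are those of the series for $\lambda\Theta(w,\xi)$, since no fraction of denominator less than $L$ lies between $u_1$ and $\xi$. By $(*)$, multiplying by $\Pi$ and the other factors of $D$ creates no new terms with $\nu\in[1,L)$. Hence
\[\Lambda_n\big(D\,\lambda\Theta(u_0,u_1)\big)=\Psi(n\xi)\qquad(1\le n<L).\]

Consider the terms with $S_{k+1}\le N^2/L^2$. Here $|\det(u_k,u_{k+1})|\le2K^6$, and $|\lambda|\le K/L$ on both vectors. After multiplication by $\Pi D$, these terms for both $\xi_i$ involve at most $K^7$ roots of unity in all. So they contribute to $\Lambda_n$ for at most $K^7$ values of $n\in[1,L)$. Choose $I$ to avoid these values. After multiplication by $D$ their total size is at most $K^8/L$.

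Consider the terms with $N^2/L^2<S_{k+1}\le N^{10}$. Here the determinant is at most $2K^4L^4$ and $|\lambda|\le K^2L^4N^{-2}$. After multiplication by $D$ or $\Pi D$ their total size is at most $L^9N^{-2}$.

There may remain a last term with $S_{k+1}>N^{10}$. Subdivide it along those convergents at which $\psi\ne1$. As $\psi$ is not trivial on a basis, the resulting cones have determinant at most $K$. We have $|1-g|\ge4/N$ for $1\ne g\in\mu_N$, and the sum of $|\lambda|$ over these convergents is $O(1/S_k)$. So this term has size $O(K^3N^{-6})$. This proves (i).

In (ii) only the first two kinds of terms occur, and $|\det(u_0,u_1)|\le2K^2L^2$. Both claims follow.

For (iii), let $u_1$ and $u_1'$ be the vectors attached to $\xi_1$ and $\xi_2$. The difference of the two first terms is
\[(\lambda_{\xi_1}-\lambda_{\xi_2})\Theta(u_0,u_1)+\lambda_{\xi_2}\Theta(u_1',u_1).\]
Here $|\lambda_{\xi_2}|\le2/L$ on $u_1$ and $u_1'$, and $|\det(u_1',u_1)|\le4K$. So $D$ times this difference has size at most $K^2/L$. The other terms were bounded above.
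\end{proof}

We now show that integrality of a difference of two cone sums forces the cones to be almost congruent. We begin with a small observation.

\begin{lemma}\label{lem:sign}
Let $\xi$ be $K$-good, $c\in\{1,2\}$ and $\delta<1/(20K)$. Suppose $\dist(n\xi',c\BZ)$ and $\dist(n\xi,c\BZ)$ differ by at most $\delta$ for four consecutive $n$. Then $\xi'$ is within $2\delta$ of $\pm\xi+c\BZ$.
\end{lemma}

\begin{proof}
For each of these $n$, one of $n(\xi'\mp\xi)$ is within $\delta$ of $c\BZ$. If two consecutive $n$ admit the same sign, subtract. Otherwise both $2(\xi'-\xi)$ and $2(\xi'+\xi)$ are within $2\delta$ of $\BZ$. Then $4\xi$ is within $4\delta$ of $\BZ$, contrary to goodness.
\end{proof}

\begin{lemma}\label{lem:match}
For each $M\ge1$ there is $M'$ with the following property. Fix $\varepsilon>0$, let $N$ be large, and let $\max(c,N^\varepsilon)\le K\le N^{1/M'}$. Let $\xi_1,\xi_2$ be $K$-good, and suppose that $\Delta=\xi_2-\xi_1$ satisfies $|\Delta|\ge1/K$. Suppose that
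\[m(1-W)^2\,\frac{F(\xi_2)-F(\xi_1)}{\Delta}\in\CO\]
for an integer $1\le m\le K$. Then $|\xi_2-(k\pm\xi_1)|\le K^{-M}$ for some $k\in c\BZ$, where the sign is $+$ if $c\ge3$ and is $-$ if $c=1$.
\end{lemma}

\begin{proof}
Put $\delta=K^{-2M-20}$. By Dirichlet's theorem there is a positive integer $n_0=O(K^2\delta^{-2})$ with $n_0\xi_i\equiv\delta_i\pmod c$ and $|\delta_i|\le\delta$ for $i=1,2$. By goodness, $|\delta_i|\ge1/(Kn_0)$. Put $R=\lceil K^4n_0/\delta\rceil$, and apply Proposition~\ref{prop:extract} with $L=(4n_0R^2)^2$. This is allowed if $M'$ is large. Let $\phi(n)=\Phi(n\xi_2)-\Phi(n\xi_1)$. By \eqref{eq:Phi}, for $n\in I$ we obtain $\theta_n\in\BZ[\om]$ with
\[\theta_n=\frac m\Delta\,\phi(n)+Q(n)+O(1/N)\]
in every complex embedding. Here $Q$ is linear if $c\ge2$, and $Q(n)=\frac12m(\xi_1+\xi_2)n^2$ if $c=1$.

In every embedding $\Phi$ is $K$-Lipschitz and is bounded by $K^2$. Fix $n$ in the first half of $I$. The third differences of $l\mapsto\theta_{n+ln_0}$, for $0\le l\le R^2$, are algebraic integers of size $O(K^3\delta)$, so they vanish. Thus $\phi(n+ln_0)$ is within $O(K/N)$ of a quadratic polynomial in $l$. This polynomial is $O(K^2)$ on $[0,R^2]$, so it varies by $O(K^2/R)$ on $[0,R]$.

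On the other hand, the average of $\Phi(n\xi_i+l\delta_i)$ over $0\le l<R$ differs from the mean value of $\Phi$ by $O(K\delta+K^3/(R|\delta_i|))=O(K\delta)$. The mean values cancel in $\phi$. We conclude that $\phi(n)=O(K\delta)$ for all $n$ in the first half of $I$.

If $c\ge3$, take the embedding with $\om=e^{2\pi i/c}$. Then $\Phi$ traverses a regular $c$-gon at constant speed at least $\frac12$. So $n\Delta$ is within $O(K\delta)$ of $c\BZ$, and we subtract two consecutive $n$.

If $c\le2$, the formulas for $\Phi$ show that $\dist(n\xi_1,c\BZ)$ and $\dist(n\xi_2,c\BZ)$ differ by $O(\sqrt{K\delta})$. Lemma~\ref{lem:sign} gives the conclusion with one of the two signs, and with error $O(K^{-M-9})$. If $c=1$, a second difference of $\theta_n$ shows that $m(\xi_1+\xi_2)$ is within $O(K^3\delta)$ of $\BZ$. The sign $+$ would then put $2m\xi_1$ within $O(K^{-M-8})$ of $\BZ$, contrary to goodness.
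\end{proof}

\section{The Structure of $X(r)$}\label{sec:structure}

Let $V$ be a component of $X(r)$, and let $\zeta\in J(V)$ have the largest possible order $d$. In this section we assume that
\[A^{C_1}<d<p .\]
Put $K=d^\varepsilon$. All exponents written $O(1)$ are absolute. We choose the absolute constant $\varepsilon>0$ last, small enough that the results of Section~\ref{sec:cones} apply to every power of $K$ which occurs. Then we choose $C_1$ so that $d$ is large and $K\ge A+2$.

The letter $\psi$ denotes $\psi_\zeta$ if $p$ is odd, and either of $\psi_{\pm\zeta}$ if $p$ is even. Its image is $\mu_N$ with $N=\operatorname{lcm}(2,d)$. Let $\be=(0,1)$, and write $F_\infty$ for the function $F$ in the standard frame $((1,0),\be)$, in which $c=2$. By \eqref{eq:B}, \eqref{eq:Psi} and Proposition~\ref{prop:divisible},
\begin{equation}\label{eq:integral}
2dF_\infty(r)=\frac dp\,B(\pm\zeta)\in\CO .
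\end{equation}

\begin{definition}
For a slope $s\ne\infty$ with $\psi(s)=-1$, define $\tau(s)$ by $\Theta(\infty,s)-\tau(s)\be\in\BC s$. Let $\CZ$ consist of $\infty$ and of the slopes $s$ such that $\psi(s)=-1$ and $\tau(s)=\tau(r)$ for each $\psi$.
\end{definition}

Direct summation gives $\Theta(\infty,0)=\frac{1+W}{8(1-W)}\be$, with $W=\pm\zeta$. Applying $\lambda_s$ to $\Theta(\infty,s)$, we get
\begin{equation}\label{eq:tau}
\tau(s)=\frac{1+W}{8(1-W)}-F_\infty(s).
\end{equation}
In particular $16d\,\tau(r)\in\CO$. In view of Lemma~\ref{lem:variation}, one should think of $\CZ$ as the set of slopes whose character varieties have the same first variation at $P_\zeta$ as $X(r)$.

\begin{lemma}\label{lem:invariance}
The set $\CZ$ is invariant under $\Gamma_\infty$. Suppose that in some frame $\gamma$ has the form $nw+jv\mapsto nw+(kn\pm j)v$, where $\psi(v)\ne1$ if the sign is $+$. If $\gamma$ preserves each $\psi$ and $\gamma\infty\in\CZ\setminus\{\infty\}$, then $\gamma\CZ=\CZ$.
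\end{lemma}

\begin{proof}
For $\psi(s)\ne1$ put $Y(s)=\Theta(\infty,s)-\tau(r)\be$. Then $s\in\CZ$ means that $\psi(s)=-1$ and $Y(s)\in\BC s$ for each $\psi$. If $\gamma$ preserves $\psi$, then by ($\Theta1$) and ($\Theta2$) the vector
\[E=Y(\gamma s)-\det\gamma\cdot\gamma Y(s)\]
does not depend on $s$. It suffices to show that $E=0$. The elements of $\Gamma_\infty$ are the maps $(m,j)\mapsto(m,2km\pm j)$, and for these we take $s=\infty$.

For the other maps, $s=\infty$ gives $E\in\BC\gamma\be$. We also have $\gamma E=E$. For the sign $+$ this follows by taking $s=v$. For the sign $-$ it follows by replacing $s$ with $\gamma s$. But $\gamma\be$ is not an eigenvector of $\gamma$, so $E=0$.
\end{proof}

\begin{definition}
A pair of distinct slopes $(s,s')$ is \emph{$K$-regular} if $|\det(\eta,s)\det(\eta,s')|\ge|\det(s,s')|/K$ for all $\eta\in\BZ^2$ for which the left side is not zero. A slope $s$ is $K$-regular if $(\infty,s)$ is.
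\end{definition}

The notion for pairs is $\GL_2(\BZ)$-invariant. By the theory of continued fractions, $r$ is $(A+2)$-regular. If $s,s'$ have coordinates $\xi,\xi'$ in some frame, the condition reads $|\lambda_\xi\lambda_{\xi'}|\ge|\xi-\xi'|/K$. From $\lambda_\xi-\lambda_{\xi'}=n(\xi-\xi')$ we get two rules, in which only nonzero values are meant.
\begin{enumerate}
\item[(R1)] If the pair is $K$-regular and $|\xi-\xi'|\ge1/K'$, then $|n\lambda_\xi|\ge1/\max(2K,K')$. Indeed, either $|\lambda_\xi|\ge|\xi-\xi'|$, or $0<|\lambda_{\xi'}|\le2|n(\xi-\xi')|$.
\item[(R2)] If $|n\lambda_\xi|\ge1/K$, $|n\lambda_{\xi'}|\ge1/K$ and $|\xi-\xi'|\le1$, then the pair is $2K$-regular. Indeed, for $n\neq0$ we have $(\xi-\xi')/(\lambda_\xi\lambda_{\xi'})=1/(n\lambda_{\xi'})-1/(n\lambda_\xi)$.
\end{enumerate}

We first find the place where the fold will occur.

\begin{lemma}\label{lem:locate}
There is an integer $q'$ with $|r-q'/d|\le K^{O(1)}d^{-2}$. If $s\in\CZ\cap(0,1)$ is $K^{O(1)}$-regular, then $|s-r|\le K^{O(1)}d^{-2}$.
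\end{lemma}

\begin{proof}
The equation $\psi_\zeta(s)=-1$ gives $d\mid2\den s$. So $r$ and $s$ are $K^{O(1)}$-good in the standard frame. Apply Proposition~\ref{prop:extract}(i) with $L=K^{O(1)}$. By \eqref{eq:integral}, $d\la nr\ra$ is within $K^{O(1)}/d$ of an integer for $n\in I$. Hence so is $ndr$, and subtracting two consecutive $n$ proves the first claim. By \eqref{eq:tau} we have $F_\infty(s)=F_\infty(r)$. So $\la ns\ra$ and $\la nr\ra$ differ by at most $K^{O(1)}d^{-2}$ for $n\in I$. Now use Lemma~\ref{lem:sign}.
\end{proof}

Let $v$ be the slope $q'/d$, and write $(d,q')=h\cdot v$ with $v$ primitive and $p_v=\den v=d/h$. Since $d<p$ we have $v\ne r$. Regularity of $r$ gives $p_v^2|r-v|\ge1/K$, so $h\le K^{O(1)}$. From now on $\om=\psi(v)$. Its order $c$ divides $2h$.

We use frames $(w,v)$. Let $[s,s']$ be the distance between the coordinates of $s$ and $s'$ in such a frame. It does not depend on $w$, and
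\begin{equation}\label{eq:bracket}
[s,s']=\frac{|\det(s,s')|}{|\det(v,s)\det(v,s')|},\qquad[\infty,s]=\frac1{p_v^2\,|s-v|}.
\end{equation}
We call a map $nw+jv\mapsto nw+(kn\pm j)v$ a \emph{translation} or a \emph{reflection} at $v$, according to the sign. It acts by $\xi\mapsto k\pm\xi$, so it preserves $[\ ,\ ]$.

\begin{proposition}\label{prop:fold}
Let $M$ be an absolute constant. Let $s\in\CZ\cap(0,1)$ be $2K$-regular, with $s\ne v$. Then there is a translation or reflection $\gamma$ at $v$ which preserves $\CZ$ and each $\psi$, and which satisfies $[\gamma\infty,s]\le K^{-M}$. If $\om\ne\pm1$, then $\gamma$ is a translation. If $\om=1$ for some $\psi$, then $\gamma$ is a reflection and does not depend on $s$.
\end{proposition}

\begin{proof}
We may take $M$ as large as we like. Let $\xi_1,\xi_2$ be the coordinates of $\infty$ and $s$, and let $\Delta=\xi_2-\xi_1$. By \eqref{eq:bracket}, Lemma~\ref{lem:locate} and regularity, $K^{-O(1)}\le|\Delta|\le2K$. Choose $w$ so that $1\le\xi_1,\xi_2\le3K$.

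Since $d\mid2\den s$, the number $ds-q'$ is a nonzero multiple of $d/(2\den s)$. Hence
\begin{equation}\label{eq:square}
\den s\ge d^2K^{-O(1)}.
\end{equation}
So $\den\xi_1=p_v$ and $\den\xi_2=\den s/(p_v|\Delta|)$ are both at least $dK^{-O(1)}$. By (R1), $\xi_1$ and $\xi_2$ are $K_1$-good for some $K_1=K^{O(1)}$. We take $K_1$ to exceed $4K$, $1/|\Delta|$ and $32h^2$. Put $m=16hc$.

Put $H(\xi)=(F(\xi)-F(\xi_1))/(\xi-\xi_1)$. Let $t\neq\infty$ be a slope with good coordinate $\xi$. Apply $\lambda_\xi=\lambda_{\xi_1}+(\xi-\xi_1)n$ to $\Theta(\infty,t)=\Theta(w,t)-\Theta(w,\infty)$. This gives
\begin{equation}\label{eq:frame}
n(\be)\,\tau(t)=H(\xi)-n\big(\Theta(w,\infty)\big),\qquad n(\be)=\pm p_v .
\end{equation}
We know that $16hp_v\tau(s)\in\CO$. By ($\Theta3$), $8(1-W)^2n(\Theta(w,\infty))\in\CO$. Therefore $m(1-W)^2H(\xi_2)\in\CO$.

Lemma~\ref{lem:match} now provides $\gamma:\xi\mapsto k\pm\xi$, with $c\mid k$, such that $|\gamma\xi_1-\xi_2|\le K_1^{-M}$. It is a translation if $c\ge3$ and a reflection if $c=1$, so it preserves $\psi$. If $p$ is even, the two choices of $\psi$ give the same $\gamma$, because $2\xi_1$ is at distance at least $1/(2K_1)$ from $\BZ$. Also $\gamma\infty\ne\infty$.

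By Lemma~\ref{lem:invariance} and \eqref{eq:frame}, $\gamma$ preserves $\CZ$ provided that $H(\gamma\xi_1)=H(\xi_2)$ for each $\psi$. We have $\Phi(n\gamma\xi_1)=\Phi(n\xi_1)$ for all $n$. So \eqref{eq:Psi} and \eqref{eq:Phi} give
\begin{equation}\label{eq:H}
H(\gamma\xi_1)=\frac{1+\om}{2(1-\om)}\,\frac W{(1-W)^2}\quad(c\ge2),\qquad H(\gamma\xi_1)=\frac k2\,\frac{W(1+W)}{(1-W)^3}\quad(c=1).
\end{equation}
Hence the following number lies in $\CO$:
\begin{multline*}
m(1-W)^3\big(H(\xi_2)-H(\gamma\xi_1)\big)\\
=\frac m\Delta(1-W)^3\Big(F(\xi_2)-F(\gamma\xi_1)-(\xi_2-\gamma\xi_1)H(\gamma\xi_1)\Big).
\end{multline*}
Apply Proposition~\ref{prop:extract}(iii) to the $K_1$-good numbers $\xi_2$ and $\gamma\xi_1$, with $L=\lceil K_1^{20}\rceil$ and $M>120$. After multiplication by $D$, the right side has size $O(K_1^{11}/L+K_1^{4-M})$, which is less than $1$. So it vanishes, as required.

Finally suppose that $c=1$. In any frame in which the coordinates involved are positive, \eqref{eq:frame} and \eqref{eq:H} show that the equation $\tau(\gamma\infty)=\tau(r)$ determines $k$. So $\gamma$ does not depend on $s$.
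\end{proof}

We now fold repeatedly. The point to check is that the regularity constant does not grow.

\begin{proposition}\label{prop:descent}
There are slopes $r=s_0,s_1,\dots,s_l$ in $\CZ\cap(0,1)$ with strictly decreasing denominators such that $s_{i+1}=\delta_i\gamma_i^{-1}s_i$, and either $s_l=v$ or $s_l=\gamma_l\infty$. Here $\delta_i\in\Gamma_\infty$, and $\gamma_i$ is given by Proposition~\ref{prop:fold} for $s_i$.
\end{proposition}

\begin{proof}
Along with $s_i$ we construct $s_i^*$ so that $(s_i^*,s_i)$ is a $\GL_2(\BZ)$-translate of $(\infty,r)$ and $|s_i^*-s_i|\ge1/K$. We start with $s_0^*=\infty$. By (R1) in the standard frame, $s_i$ is $2K$-regular.

Stop if $s_i=v$. Otherwise apply Proposition~\ref{prop:fold} with a large $M$, and put $t=\gamma_i^{-1}s_i\in\CZ$. Stop if $t=\infty$. In what follows, the exponents $O(1)$ do not depend on $M$ or on $i$. By \eqref{eq:bracket},
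\[\den t=\den s_i\cdot[\gamma_i\infty,s_i]/[\infty,s_i]<\den s_i .\]
The coordinates of $\infty$ and $t$ are $\xi_1$ and $\gamma_i^{-1}\xi_2$, so (R2) shows that $t$ is $K^{O(1)}$-regular. Choose $\delta_i\in\Gamma_\infty$ with $s_{i+1}=\delta_it\in(0,1)$. By Lemma~\ref{lem:locate}, $s_{i+1}$ is within $K^{O(1)}d^{-2}$ of $r$ and of $v$. But $|t-v|\ge K^Md^{-2}$ by \eqref{eq:bracket}. So $\delta_i\ne1$ if $M$ is large enough.

Put $s_{i+1}^*=\delta_i\gamma_i^{-1}s_i^*$. Since $|s_i^*-v|\ge1/(2K)$, we have $[\infty,s_i^*]\le2K/p_v^2$. Therefore
\[[\infty,\gamma_i^{-1}s_i^*]=[\gamma_i\infty,s_i^*]\ge[\infty,s_i]-K^{-M}-2K/p_v^2\ge K^{-O(1)}.\]
So $\gamma_i^{-1}s_i^*$ is within $K^{O(1)}d^{-2}$ of $r$, and $s_{i+1}^*$ is equally close to $\delta_ir$. The slope $r$ is at distance at least $1/K$ from $\BZ$, so $|\delta_ir-r|\ge2/K$. Hence $|s_{i+1}^*-s_{i+1}|\ge1/K$. The process ends because the denominators decrease.
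\end{proof}

We can now prove a slightly stronger form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:order}
Let $d$ be the largest order of an element of $J(V)$. If $A^{C_1}<d<p$, then $d\le p^{0.55}$ and $V$ is of type (b), (c) or (d). In case (c), the order of $\om$ divides $2p$ and is at most $A+3$.
\end{theorem}

\begin{proof}
The bound on $d$ is \eqref{eq:square} with $s=r$. Each $\gamma_i$ is compatible, since for $p$ even it preserves $\psi_{-\zeta}/\psi_\zeta$. There are three cases.

First assume that $\om=-1$ for each $\psi$. Then the $\gamma_i$ lie in $\Gamma_v$, so $r$ is in the $\la\Gamma_\infty,\Gamma_v\ra$-orbit of $\infty$ or $v$. The denominator $p_v$ has the parity of $p$. For $p$ odd this is because the group preserves slopes modulo $2$. For $p$ even it is because $\psi_\zeta(v)=\psi_{-\zeta}(v)$. By \cite{ORS}, $X(v)\subset X(r)$, and $P_\zeta\in X(v)$ by \eqref{eq:dihedral}. Since $X(v)$ is a hypersurface in $\BA$ and $V$ is the only component of $X(r)$ through $P_\zeta$, we get $V\subset X(v)$. This is (b).

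Next assume that $\om=1$ for some $\psi$. Then $v\notin\CZ$, all the $\gamma_i$ are equal to one reflection $\sigma$, and $s_l=\sigma\infty$. Since $\sigma\Gamma_\infty\sigma=\Gamma_{s_l}$, the slope $r$ is in the $\la\Gamma_\infty,\Gamma_{s_l}\ra$-orbit of $\infty$ or $s_l$. If $l>0$, the argument of the first case gives (b) with $r'=s_l$.

If $l=0$, then $\sigma$ exchanges $\infty$ and $r$. It has trace $0$ and determinant $-1$, so
\begin{equation}\label{eq:sigma}
\sigma=\pm\begin{pmatrix}-q&p\\(1-q^2)/p&q\end{pmatrix}
\end{equation}
and $q^2\equiv1\pmod p$. At a point $(x,y,z)\in V$ near $P_\zeta$, the numbers $T_{\sigma s}$ solve \eqref{eq:edge} and \eqref{eq:cubic}, and they equal $2$ for $s=\infty$ and $s=r$. So they are the traces at a point $(x,y,z')$ with $T_r=2$. This point is also near $P_\zeta$, because $\sigma$ preserves $\psi_\zeta$. By Lemma~\ref{lem:model}, $z'=z$. This is (d).

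Finally assume that $\om=\psi_\zeta(v)\ne\pm1$. Again $v\notin\CZ$, so $r$ is in the orbit of $\infty$ under $\Gamma_\infty$ and the $\gamma_i$. Each $\gamma_i$ is a translation by some $k_i\in c\BZ$, and $0<|k_0|\le[\infty,r]+1\le A+3$. Let $\Sigma\subset\BA$ be the hypersurface $T_v=-\om-\om^{-1}$, which contains $P_\zeta$. On $\Sigma$, equation \eqref{eq:edge} reads
\[T_{w+(j+1)v}-(\om+\om^{-1})T_{w+jv}+T_{w+(j-1)v}=\kappa_{w+(j+1)v}.\]
The right side has period $1$ or $2$ in $j$. In the second case $k_i$ is even, by compatibility. As $\om\ne\pm1$, every solution is the sum of a sequence of that period and a combination of $\om^j$ and $\om^{-j}$. So it has period $k_i$. Hence $T_{\gamma_is}=T_s$ on $\Sigma$ for all $s$, and $T_r=T_\infty=2$ on $\Sigma$. By Lemma~\ref{lem:model}, $V\subset\Sigma$. This is (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are at most $A^{2C_1}$ roots of unity of order at most $A^{C_1}$. So if $\deg V>A^{2C_1}$ then $d>A^{C_1}$. If $d=p$ we have (a), and otherwise Theorem~\ref{thm:order} applies.
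\end{proof}

\section{Irreducibility and the Canonical Component}

In this section $p>A^C$, with $C$ large. In particular $q\not\equiv\pm1\pmod p$, so $\fb(r)$ is hyperbolic.

\begin{proposition}\label{prop:principal}
All primitive dihedral characters lie on one component, which is defined over $\BQ$.
\end{proposition}

\begin{proof}
Let $\zeta$ have order $p$, and let $V$ be the component through $P_\zeta$. It is defined over $\BQ(\zeta)$, and its conjugates are the components through the conjugates of $P_\zeta$. Suppose that it is not defined over $\BQ$. Then it is moved by the factor $(\BZ/\ell^k)^*$ of the Galois group, for some prime power $\ell^k$ exactly dividing $p$. Let $f$ be the order of this factor, which is even.

At least $f/2$ of the images $\zeta'$ of $\zeta$ under this factor are not in $J(V)$. Normalize valuations above $\ell$ so that $\ell$ has valuation $1$. Each $\zeta-\zeta'$ has valuation at least $1/f$. By Proposition~\ref{prop:divisible}, $B(\zeta)$ has valuation at least $\frac12$ at every prime above $\ell$.

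We will use Proposition~\ref{prop:extract}(ii) in the standard frame, with $\xi_1=\xi_2=r$, $K=N^\varepsilon$ and $L=\lceil K^{20}\rceil$.

Suppose first that $\ell\le p^{1/3}$. Modulo $\ell$, the polynomial $B$ is divisible by the $(f/2)$th power of the cyclotomic polynomial of order $p/\ell^k$. Since $(\BZ/\ell^{k-1})^*$ has order at most $f/2$, it is divisible by the cyclotomic polynomial of order $p/\ell$. So $\ell\mid B(\zeta^\ell)$. For $\psi=\psi_{\zeta^\ell}$ this says that $2(p/\ell)F_\infty(r)\in\CO$, and we have $p\le N^{3/2}$. Hence $(p/\ell)\la nr\ra\in\BZ$ for all $n\in I$. Two consecutive $n$ give $\ell\mid q$, a contradiction.

Suppose now that $\ell>p^{1/3}$, and take $\psi=\psi_\zeta$. Then $\theta=8pDF_\infty(r)=4DB(\zeta)$ is an integer combination of at most $L^4<(\ell-1)/2$ roots of unity. Write it as a polynomial of degree less than $\ell^k$ in a primitive $\ell^k$th root of unity $Y$, with coefficients in $\BZ[\mu_{N/\ell^k}]$. Reduce the coefficients modulo any prime above $\ell$. The resulting polynomial is divisible by
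\[(Y-1)^{f/2}=(Y^{\ell^{k-1}}-1)^{(\ell-1)/2}.\]
Sort its terms by their exponents modulo $\ell^{k-1}$. We get polynomials in $Y^{\ell^{k-1}}$ of degree less than $\ell$, each with fewer than $(\ell-1)/2$ terms and each vanishing to order $(\ell-1)/2$ at $1$. By Vandermonde's determinant they are zero. So $\ell\mid\theta$. Applying $\Lambda_n$ to $\theta/\ell$ gives $4(p/\ell)\la nr\ra\in\BZ$ for $n\in I$. Hence $\ell\mid4q$, again a contradiction.
\end{proof}

To place the canonical component we use the following known results on cone manifolds. Give $\fb(r)$ the cone angle $\alpha$ along each component. There is $\alpha_0<\pi$ such that $(S^3,\fb(r))$ has a hyperbolic cone structure for $\alpha<\alpha_0$, a Euclidean one for $\alpha=\alpha_0$, and a spherical one for $\alpha_0<\alpha\le\pi$ \cite{Porti,PW}. The holonomy characters form a continuous path starting at a discrete faithful character. At $\alpha_0$ one takes the rotational part of the holonomy, and beyond $\alpha_0$ one takes either factor of its lift to $\mathrm{SU}(2)\times\mathrm{SU}(2)$ \cite{PW}. These characters are smooth points of the character variety, by \cite{HK}, \cite{PW} and \cite{Weiss} in the hyperbolic, Euclidean and spherical cases respectively.

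\begin{lemma}\label{lem:cone}
Every canonical component contains points $P_{\zeta_+}$ and $P_{\zeta_-}$ such that $\zeta_\pm^2$ has order $p/\gcd(p,q\pm1)$.
\end{lemma}

\begin{proof}
A path of smooth points stays on one component. At $\alpha=\pi$ the cone manifold is the spherical orbifold doubly covered by the lens space $L(p,q)$, whose group is generated by $ab$. A generator of this group acts on $S^3$ by multiplication on the two sides by $e^{\pi i(1\pm q)/p}$. The images of these two elements in $\mathrm{SO}(3)$ have the stated orders. This proves the claim for one canonical component. The others are obtained by changing the signs of the meridians and by complex conjugation, and neither affects the order of $\zeta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canonical}]
Proposition~\ref{prop:principal} gives $X_{pr}(r)$. By Theorem~\ref{thm:order} it contains every $P_\zeta$ with $\zeta$ of order greater than $p^{0.55}$. Since $p$ has $p^{o(1)}$ divisors, this omits at most $p^{3/5}$ elements of $\mu_p$. The bound on the degree follows.

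Let $X_0$ be a canonical component. The product of the two orders in Lemma~\ref{lem:cone} is at least $p/2$, so one of them exceeds $A^{C_1}$. Hence $X_0$ is of one of the types (a)--(d). It is not of type (c), since a discrete faithful representation has no elliptic elements. If it were of type (b), then $\alpha_{r'}$ would be trivial in the group of $\fb(r)$. This would give $X(r)\subset X(r')$, which is impossible since $X(r')$ has smaller degree. So $X_0=X_{pr}(r)$ if $q^2\not\equiv1\pmod p$.

Suppose that $p$ is odd and $q^2\equiv1\pmod p$. Then $d_\pm=\gcd(p,q\pm1)$ are coprime with product $p$, and $J(X_0)$ has elements of both orders. So $X_0$ is defined over $\BQ(\mu_{d_+})\cap\BQ(\mu_{d_-})=\BQ$, and $J(X_0)$ contains all elements of these orders. In particular $X_0$ is unique, as is known \cite{LZ}. By \eqref{eq:sigma}, the involution $T_s\mapsto T_{\sigma s}$ of $X(r)$ sends $P_\zeta$ to $P_{\zeta^q}$. It fixes the points of order $d_\pm$, and so it fixes $X_0$ pointwise by Lemma~\ref{lem:model}. It moves the primitive points. Hence $X_0\ne X_{pr}(r)$.

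Lastly, suppose that the proof of Theorem~\ref{thm:order} ends in (d) for a component $V$. Then $v$ is fixed by $\sigma$, so $v=(q\pm1)/p$ and $p_v=d_\mp$. Also $\psi_\zeta(v)=1$ and $d=hp_v$ is odd, so $d=p_v$. Therefore $V=X_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
Every $\zeta\ne1$ in $\mu_p$ has order greater than $A^C$. So by Theorem~\ref{thm:order} each component other than $X_{pr}(r)$ is of type (b), (c) or (d). Type (c) cannot occur, since $2p$ has no divisor between $3$ and $A+3$. In type (b), parity shows that $r$ is in the orbit of $r'$. Conversely, a slope $r'$ as in the statement gives a nonempty proper subvariety $X(r')\subset X(r)$ of the same dimension. If $q^2\equiv1\pmod p$, then $X_0(r)\ne X_{pr}(r)$.
\end{proof}

\section{Components of Small Degree}

In this section $A$ is bounded, and constants may depend on the bound. Let $E_1,\dots,E_n$ be the Farey edges which separate $\infty$ from $r$, in order. Write $E_i=\{u_i,w_i\}$ with $u_i<r<w_i$, and represent both slopes by vectors with positive denominator. Each vertex lies on at most $A+1$ of these edges, and $n\to\infty$ as $p\to\infty$. The next lemma uses an argument of Bowditch \cite{Bowditch}.

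\begin{lemma}\label{lem:bounded}
Let $\beta=4+(|x|+|y|)^2$ and suppose that $n>A+1$. On $X(r)$ we have $|T_s|\le\beta^{O(1)}$ for every endpoint $s$ of every $E_i$.
\end{lemma}

\begin{proof}
Note that $|\kappa_s|\le\beta-4$. Suppose that $|T_u|,|T_w|>\beta$ on a Farey edge $\{u,w\}$. By \eqref{eq:edge}, one of the two opposite vertices $t$ has $|T_t|\ge\max(|T_u|,|T_w|)$. Crossing the edge $\{u,t\}$ or $\{w,t\}$ gives a new value of modulus at least $(\beta-1)|T_t|-(\beta-4)\ge|T_t|$. By induction $|T_s|>\beta$ on that whole side of the edge.

Since $T_\infty=T_r=2$, each $E_i$ therefore has an endpoint with $|T_s|\le\beta$. Choose one for each $i$. Consecutive choices are equal or adjacent, and at most $A+1$ of them in a row are equal. So each $E_i$ is within $A+2$ triangles of an edge with $|T_s|\le\beta$ at both ends. Equation \eqref{eq:cubic} bounds the values at the vertices opposite that edge, and \eqref{eq:edge} then bounds the values on $E_i$.
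\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:new}]
Suppose that all elements of $J(V)$ have order at most $A^{C_1}$. We show that $V$ is not new if $p$ is large. The theorem then follows from Theorems~\ref{thm:order} and~\ref{thm:canonical}, since the proof of the latter shows that a canonical component is new.

The product $f$ of the distinct conjugates of $f_V$ is an integer polynomial, monic in $z$, of bounded degree in $z$. Let $s$ be an endpoint of some $E_i$. Consider the characteristic polynomial of multiplication by $T_s$ on $\BZ[x,y][z]/(f)$, omitting $y$ if $p$ is odd. Its coefficients are integer polynomials in $x,y$, and by Lemma~\ref{lem:bounded} they are bounded by $\beta^{O(1)}$ everywhere. By Cauchy's estimates there are boundedly many possibilities for this polynomial. Hence the restrictions of these $T_s$ to $V$ form a set of bounded size.

So for $n$ large there are $i<j<n$ such that $(u_i,w_i)\equiv(u_j,w_j)\pmod2$ and
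\[(T_{u_i},T_{w_i},T_{u_i+w_i})=(T_{u_j},T_{w_j},T_{u_j+w_j})\quad\text{on }V.\]
Let $\gamma$ send $(u_i,w_i)$ to $(u_j,w_j)$. It is the identity modulo $2$, so it is compatible, and $T_{\gamma s}=T_s$ on $V$ for all $s$. Write $r=ku_j+lw_j$ with $k,l>0$. Then $r'=\gamma^{-1}r=ku_i+lw_i$ has denominator less than $p$ and of the same parity. On $V$ we have $T_{r'}=T_r=2$. By Lemma~\ref{lem:model}, $V$ is a component of $X(r')$.
\end{proof}

\end{document}
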